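\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}{Problem}

\newcommand{\fk}[1]{\mathfrak{#1}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Diff}{\mathbf{Diff}}
\newcommand{\ddt}{\tfrac{d}{dt}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
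\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[The differential Abhyankar problem in arbitrary dimension]{On the Galois groupoids of an affine differential algebra. The differential Abhyankar problem in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ramis's theorem, the differential analogue of Abhyankar's conjecture, lists the Galois groups of linear differential equations without singularities on an affine complex curve. We solve the same problem over any finitely generated differential domain $A$, of any dimension, whose fraction field has as constants an algebraically closed ground field of characteristic zero. The main theorem says that a differential embedding problem over $A$ whose kernel is generated by tori can be solved on every torsor lifting the given one. It follows that a $G$-torsor over $A$ carries a connection with Galois group $G$ if and only if it is irreducible and the additive characters of $G^\circ$ embed equivariantly in a cokernel of the derivation. For a simple derivation $\partial$ of a polynomial ring $A$, the Galois groups are exactly the connected groups with $\dim\Hom(G,\Ga)\leq\dim A/\partial A$. The proof replaces monodromy and Stokes multipliers by a perturbation argument on a $p$-adic disc inside one trajectory. As an application, we determine the differential fundamental groups of the polynomial rings over $\overline{\mathbb Q}$ attached to the Riccati--Airy equation and to the first Painlev\'e equation, and find that they are isomorphic.
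\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{Motivation, background and overview}
Picard--Vessiot theory does not need a base field. Over simple differential rings it was developed by Andr\'e \cite{Andre}, see also \cite{Maurischat}. El Kaoutit and G\'omez-Torrecillas \cite{EG} put it in the language of groupoids. They attach to the ring $U$ of differential operators a commutative Hopf algebroid $U^\circ$, its finite dual, and for $A=\mathbb C[x]$ they identify the Galois groupoid of a differential module with a finitely generated Hopf subalgebroid of $U^\circ$. To know $U^\circ$ one must then answer two classical questions over the ring $A$. The \emph{inverse problem} asks which groups, or groupoids, occur. The \emph{embedding problem} asks how they fit together.

Over fields much is known. Every linear algebraic group is a Galois group over $k(x)$, for $k$ algebraically closed of characteristic zero \cite{TT,MS,Hartmann}, and such results pass to finitely generated differential fields \cite{BHH}. Embedding problems over function fields of curves were solved in \cite{BHHW,FW}. In these theorems the equation may have poles wherever it is convenient. Over a ring no poles are allowed, and there are obstructions. The main result here is due to Ramis \cite{Ramis}, see \cite{Bourbaki} and \cite[Chapter 11]{PS}. Let $X$ be a complex curve of genus $g$ with $s\geq1$ punctures, and let $G^t$ be the subgroup of $G$ generated by its tori. Then $G$ is a Galois group over $X$ if and only if $G/G^t$ is topologically generated by $2g+s-1$ elements. This is Abhyankar's conjecture on covers of affine curves in characteristic $p$, with tori in the place of Sylow $p$-subgroups. For regular singular equations with prescribed poles on the line, see the recent work \cite{BW}.

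As far as we know, no such classification was available for differential rings of dimension greater than one. Ramis's proof constructs equations from monodromy and Stokes data. Along a vector field in higher dimension there is no such construction: the general trajectory is transcendental, and it may be simply connected.

In this paper we treat all dimensions at once. Let $X=\Spec A$ be an integral affine variety over $k$ with a vector field $\partial$ that has no non-constant rational first integral. The variety and the vector field may be singular. Call a connection along $\partial$ on a $G$-torsor \emph{full} if its Galois group is $G$. We prove (Theorem \ref{thm:main}):
\begin{quote}\itshape
If $P$ is a $G$-torsor over $X$ and $N$ is a normal subgroup of $G$ generated by tori, then every full connection on $P/N$ lifts to a full connection on $P$.
\end{quote}
This is the differential counterpart of Pop's theorem on embedding problems with quasi-$p$ kernel over affine curves \cite{Pop}. It reduces the inverse problem to linear algebra (Theorem \ref{thm:criterion}). A torsor $P$ has a full connection if and only if $Y=P/G^\circ$ is irreducible and $\Hom(G^\circ,\Ga)$ embeds, as a representation of $G/G^\circ$, in the space of regular functions on $Y$ modulo derivatives of rational functions. In particular every connected reductive group occurs over every such $A$. In dimension one we obtain a proof of Ramis's theorem that uses no Stokes phenomenon and is valid over every $k$.

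The proof rests on two observations. First, if $k$ is given a $p$-adic absolute value, then $A$ is dense in the analytic functions on a small disc of a trajectory. So any equation on that disc can be approximated by equations defined on all of $X$. Second, a $p$-adic disc is far from simply connected. We exhibit an \emph{open} set of equations on it whose Galois groups contain $[N,N]$. Openness is the delicate point, since it fails for $N$ itself: the equation of $e^t$ is a $p$-adic limit of the equations of the algebraic functions $(1+p^jt)^{1/p^j}$. The remaining torus $N/[N,N]$ is handled globally, by Ax's theorem.

Several ingredients have older sources. Our local equations are modelled on the systems with regular semisimple leading term of Mitschi and Singer \cite{MS}. Their normal form is a version of the classical splitting lemma, whose $p$-adic form goes back to Dwork and Robba, see \cite{Kedlaya}. The reduction of unipotent kernels to vector groups is Kovacic's \cite{Kovacic}. Computing a Galois group by showing that all stable lines are constant is also the strategy of Feng's solution of the inverse problem for difference equations \cite{Feng}.

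\subsection*{Description of the main results}
Section \ref{sec:prelim} fixes the language of connections on torsors and proves two facts on groups generated by tori. Section \ref{sec:disc} is local. Its result, Proposition \ref{prop:local}, provides the open set of equations mentioned above. In Section \ref{sec:lifting} these equations are globalized and Theorem \ref{thm:main} is proved.

Section \ref{sec:inverse} contains the solution of the inverse problem, for groups and for groupoids. The criterion involves two invariants of the base, its torsors and the cokernel of its derivation. We do not compute these in general, see Problem \ref{problem}. In Section \ref{sec:appl} we compute what is needed for polynomial rings having a trajectory with infinitely many poles. For them all embedding problems of connected groups are solvable, and over $\overline{\mathbb Q}$ this determines the tensor category of differential modules (Theorem \ref{thm:universal}). The section ends with the comparison with Ramis's theorem.

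\section{Preliminaries: Differential bases, torsors and algebraic groups}\label{sec:prelim}
We collect here the definitions and the standard facts that will be used. The only statements particular to our purpose are the two lemmas of Subsection \ref{ssec:tori}.

\subsection{Notations and basic notions}
The field $k$ is algebraically closed of characteristic zero, and $\otimes$ means $\otimes_k$. Algebraic groups are linear and defined over $k$, their subgroups are closed, and their representations are finite-dimensional. Lie algebras are denoted by gothic letters. We write $G^\circ$ for the identity component of $G$ and $G^t$ for the subgroup generated by all tori of $G$. The quotient $G^\circ/G^t$ is unipotent.

So that all affine curves are included, we allow a line bundle of derivations, that is, a Lie--Rinehart algebra of rank one.

\begin{definition}
A \emph{differential base} is a pair $(A,L)$, where $A$ is a finitely generated $k$-domain and $L\subseteq\Der_k(A)$ is an invertible $A$-submodule, such that $k$ is the field of constants of $L$ in $K=\Frac A$. It is \emph{simple} if $0$ and $A$ are the only $L$-stable ideals.
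\end{definition}

Throughout, $(A,L)$ is a differential base, $X=\Spec A$, and $\partial$ is a non-zero element of $L$. None of the notions below depends on the choice of $\partial$. The basic case is $L=A\partial$. If there are no non-trivial stable ideals, the condition on constants is automatic.

\begin{example}\label{ex:bases}
The following bases are simple.
\begin{enumerate}
\item A smooth affine curve, with $L=\Der_k(A)$.
\item The ring $A=k[x_1^{\pm1},\dots,x_m^{\pm1}]$ with $\partial=\sum c_ix_i\,\partial/\partial x_i$, where the $c_i\in k$ are linearly independent over $\mathbb Q$. Here $\dim A/\partial A=1$.
\item The ring obtained from (2) by adjoining a variable $t$ with $\partial t=1$. Here $\partial$ is surjective.
\end{enumerate}
Further examples are given in Example \ref{ex:painleve}.
\end{example}

\subsection{Connections on torsors}\label{ssec:conn}
Let $P=\Spec R$ be a right $G$-torsor over $X$. A \emph{connection} on $P$ is an $A$-linear rule extending each element of $L$ to a $G$-invariant derivation of $R$. There is no integrability condition, because $L$ has rank one. For a representation $V$ of $G$, the projective $A$-module $V_P=(R\otimes V)^G$ is then a differential module.

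Let $N$ be a normal subgroup of $G$. Since $P\to P/N$ is smooth, $X$ is affine and $L$ is projective, every connection on $P/N$ lifts to $P$. The lifts form an affine space under $\Hom_A(L,\fk n_P)$. We choose signs so that, when $\nabla$ is replaced by $\nabla+a$, the action of $\partial$ on $V_P$ changes by $s\mapsto a(\partial)s$. A point $q\in P(S)$ with values in a differential $A$-algebra $S$ trivializes $P$, and in this frame a connection reads $\partial+b$ with $b\in\fk g\otimes S$. In the frame $q\gamma$ the matrix is $\gamma^{-1}b\gamma+\gamma^{-1}\partial\gamma$.

\begin{definition}
A connection on $P=\Spec R$ is \emph{full} if $R$ is a domain and $\Frac R$ has constants $k$. The group $G$ is a \emph{Galois group over} $(A,L)$ if some $G$-torsor over $X$ has a full connection.
\end{definition}

We use two standard facts, see \cite[Chapter 1]{PS} and \cite{Kolchin}.
\begin{enumerate}
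\item[(PV)] A maximal differential ideal of $R\otimes_AK$ defines a reduction $P'\subseteq P_K$ of the torsor and its connection to a subgroup $G'\subseteq G$, the \emph{Galois group}. The connection is full if and only if $G'=G$, and then $R\otimes_AK$ is a simple differential ring. The Galois group of $P/N$ is $G'N/N$.
\item[(KO)] (Kolchin--Ostrowski.) Let $F$ be a differential field with constants $k$, let $\theta_1,\dots,\theta_r\in F$, and let $y_1,\dots,y_r$ be indeterminates. If $\partial y_i=\theta_i$, then $F(y_1,\dots,y_r)$ has a new constant if and only if a non-trivial $k$-linear combination of the $\theta_i$ lies in $\partial F$. If $\partial y_i=\theta_iy_i$, it has a new constant if and only if a non-trivial $\mathbb Z$-linear combination of the $\theta_i$ is a logarithmic derivative in $F$.
\end{enumerate}

\begin{remark}\label{rem:simple}
Suppose that $(A,L)$ is simple and that $P=\Spec R$ has a full connection. A non-zero differential ideal of $R$ meets $A$ non-trivially by (PV), so $R$ is simple. Consequently, if $y\in\Frac R$ and $Ly\subseteq R$, then $y\in R$, since the ideal of denominators of $y$ is differential.
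\end{remark}

\subsection{Groups generated by tori}\label{ssec:tori}
Let $N$ be generated by tori. Then $N$ is connected and $N/[N,N]$ is a torus. Fix a maximal torus $T$ and write
\begin{equation}\label{eq:dec}
\fk n=\fk z\oplus\fk m,\qquad \fk z=\fk t\oplus\fk u .
\end{equation}
Here $\fk z$ is the zero weight space of $T$, $\fk m$ is the sum of the other weight spaces, and $\fk u$ is the $T$-fixed part of the Lie algebra of the unipotent radical. Let $\fk d$ be the Lie subalgebra generated by $\fk m$.

\begin{lemma}\label{lem:d}
We have $\fk u\subseteq\fk d$, and hence $\fk n=\fk t+\fk d$.
\end{lemma}
\begin{proof}
The subalgebra $\fk d$ is normalized by $\fk z$ and $\fk m$, so it is an ideal. It is generated by nilpotent elements, so it is the Lie algebra of a connected normal subgroup $D$. The maximal torus of $N/D$ acts trivially on $\fk n/\fk d$ and is therefore central. Since $N/D$ is generated by tori, it is a torus. The elements of $\fk u$ are nilpotent, so they vanish in $\fk n/\fk d$.
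\end{proof}

\begin{lemma}\label{lem:test}
There is a representation $V$ of $N$ with the following property. If $N'\subseteq N$ is a subgroup and every $N'$-stable subspace of $V$ is $N$-stable, then $[N,N]\subseteq N'$.
\end{lemma}
\begin{proof}
Let $S_1,\dots,S_r$ be the simple factors of the adjoint semisimple quotient of $N$. By Jordan's theorem there is a $J$ such that every finite subgroup of an $S_i$ has an abelian normal subgroup of index at most $J$. The irreducible representations of such a finite group have dimension at most $J$. Choose an irreducible representation $V_i$ of $S_i$ with $\dim V_i>J$, and put $V=\fk n\oplus V_1\oplus\dots\oplus V_r$.

Let $N'$ be as in the statement, with identity component $D$. The subspace $\Lie D$ is $N'$-stable, so $D$ is normal in $N$. The group $N'$ acts irreducibly on $V_i$, so its image in $S_i$ is infinite. Hence $D$ maps onto each $S_i$, and $N/D$ is solvable. The finite subgroup $N'/D$ then lies in a maximal torus $T_1$ of $N/D$ \cite[Theorem 10.6]{Borel}. The inverse image of $\Lie T_1$ in $\fk n$ is $N'$-stable, hence $N$-stable, so $T_1$ is normal in $N/D$. As $N/D$ is generated by tori, it equals $T_1$. Thus $[N,N]\subseteq D$.
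\end{proof}

\section{Connections on a $p$-adic disc}\label{sec:disc}
In this section $N$ is generated by tori and we keep the notation of \eqref{eq:dec}. We construct an open set of $N$-connections on a disc that have no stable subspaces other than the obvious ones. The method is to put the connection in normal form on an annulus, and then to ask which stable lines extend across the hole.

\subsection{Discs and annuli}
Fix a prime $p$ and extend the $p$-adic absolute value from $\mathbb Q$ to $k$. Fix a complete algebraically closed valued extension $\Omega$ of $k$, of infinite transcendence degree over $k$. Put $\rho=|p|^{-1}$. For $1\leq r\leq\rho$ let $\cA_r$ be the ring of Laurent series $y=\sum y_jt^j$ over $\Omega$ that converge on $r^{-1}\leq|t|\leq r$, with the norm $\|y\|_r=\max_j|y_j|r^{|j|}$. Let $\cO\subset\cA_\rho$ be the subring of power series, that is, of analytic functions on the disc $|t|\leq\rho$. It is a principal ideal domain, and we denote its fraction field by $\cM$. We write $y'=dy/dt$ and $\Res y=y_{-1}$.

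The following facts are elementary, see \cite{Kedlaya}.
\begin{enumerate}
\item[(A1)] The norm $\|\cdot\|_1$ is multiplicative, and $\|y'\|_1\leq\|y\|_1$. A unit $y$ of $\cA_1$ has a single dominant monomial $y_mt^m$, and $\Res(y'/y)=m$. If $m=0$ and $y$ is a power series, then $1/y$ is a power series as well.
\item[(A2)] If $0\neq y\in\cA_r$ and $y'\in y\cA_r$, then $y$ has no zeros and is a unit.
\item[(A3)] The operator $Iy=\sum_{j\neq0}y_{j-1}t^j/j$ is bounded from $\cA_r$ to $\cA_s$ whenever $s<r$. Indeed, the $p$-adic absolute value of $1/j$ grows at most linearly in $j$.
\end{enumerate}
Finite-dimensional $k$-spaces are given the maximum norm of a fixed basis. For representations of $N$ we use a basis of weight vectors.

\subsection{A normal form on the annulus}
Fix an integer $n\geq1$, an element $h\in\fk t$ such that $\ad h$ is invertible on $\fk m$, and a polynomial $f\in\fk m\otimes k[t]$. Put
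\[
e=[h,f]\in\fk m\otimes k[t],\qquad \sigma=\tfrac12[f,e]_{\fk z}\in\fk z\otimes k[t],
\]
where subscripts denote components in $\fk z\oplus\fk m$. We consider the connections $\ddt+b$ with
\begin{equation}\label{eq:b}
b=\lambda t^nh+e+\delta,\qquad \lambda\in k,\quad \delta\in\fk n\otimes\cO,\quad \|\delta\|_\rho\leq|\lambda|^{-1},
\end{equation}
and $|\lambda|$ large. We also fix a representation $V$ of $N$. The constants implied in $O(\cdot)$, and the meaning of ``large'', depend on $n$, $h$, $f$ and $V$. They never depend on $\lambda$, on $\delta$ or on any solution considered.

\begin{lemma}\label{lem:normal}
If $|\lambda|$ is large, there are $\xi\in\fk m\otimes\cA_\rho$ and $\beta\in\fk z\otimes\cA_\rho$ such that $g=\exp\xi$ satisfies $g^{-1}(\ddt+b)g=\ddt+\beta$ on $V\otimes\cA_\rho$, and
\begin{equation}\label{eq:normal}
\xi=-\lambda^{-1}t^{-n}f+O(\lambda^{-2}),\qquad
\beta=\lambda t^nh+\delta_{\fk z}+\lambda^{-1}t^{-n}\sigma+O(\lambda^{-2})
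\end{equation}
in the norm $\|\cdot\|_\rho$. Moreover $\chi(\beta)=\chi(b)$ for the differential $\chi$ of any character of $N$.
\end{lemma}
\begin{proof}
For small $\xi\in\fk m\otimes\cA_\rho$ the exponential series converge, and the transformed connection has matrix
\begin{equation}\label{eq:gauge}
\beta(\xi)=e^{-\ad\xi}b+\frac{1-e^{-\ad\xi}}{\ad\xi}\,\xi'=\lambda t^nh+e+\lambda t^n[h,\xi]+\Psi(\xi),
\end{equation}
where
\[
\Psi(\xi)=\delta+\xi'-[\xi,e+\delta]+\tfrac12[\xi,[\xi,b]]-\tfrac12[\xi,\xi']+\cdots.
\]
On a ball $\|\xi\|_\rho\leq C|\lambda|^{-1}$ the map $\Psi$ is $O(\lambda^{-1})$ and has Lipschitz constant $O(1)$. The condition $\beta(\xi)_{\fk m}=0$ reads
\[
\xi=-\lambda^{-1}t^{-n}\big(f+(\ad h)^{-1}\Psi(\xi)_{\fk m}\big).
\]
Take $C>\|t^{-n}f\|_\rho$. For large $|\lambda|$ the right side is a contraction of the ball, and its fixed point satisfies the first formula of \eqref{eq:normal}.

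For this $\xi$ we have $[\xi,b]=e+O(\lambda^{-1})$. Since $\xi'$ has no component in $\fk z$, it follows that
\[
\Psi(\xi)_{\fk z}=\delta_{\fk z}-\tfrac12[\xi,e]_{\fk z}+O(\lambda^{-2}),
\]
which gives the second formula. The last assertion follows from \eqref{eq:gauge}, because $\chi$ vanishes on $\fk m$ and on brackets.
\end{proof}

\subsection{Stable subspaces}
The following is the main result of this section.

\begin{proposition}\label{prop:local}
Let $V$ be a representation of $N$. There is an open subset $\cU\subseteq\fk n\otimes\cO$ which meets $\fk n\otimes k[t]$ and has the following property. For $b\in\cU$, every subspace of $V\otimes\cM$ stable under $\ddt+b$ has the form $W\otimes_\Omega\cM$ for an $N$-stable subspace $W\subseteq V\otimes\Omega$.
\end{proposition}
\begin{proof}
Replacing $V$ by its exterior algebra, we need only consider stable lines. Write $V=\bigoplus V_\chi$ for the decomposition under $T$. We regard a weight $\chi$ as a linear form on $\fk z$ vanishing on $\fk u$, and call it \emph{central} if it is the restriction of a character of $N$.

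\emph{Step 1: the choice of $\cU$.} Choose $h\in\fk t$ such that $\ad h$ is invertible on $\fk m$ and the weights of $V$ take distinct values at $h$. Take $n\geq\max(2,\dim\fk m)$. Choose $f=\sum_{j<n}f_jt^j$, with $f_j\in\fk m$, such that
\begin{enumerate}
\item[(a)] $f_0,\dots,f_{n-1}$ span $\fk m$;
\item[(b)] $\chi(\sigma_{n-1})\neq0$ for each non-central weight $\chi$ of $V$, where $\sigma_{n-1}$ is the coefficient of $t^{n-1}$ in $\sigma$.
\end{enumerate}
These are finitely many Zariski open conditions on $\fk m^n$, so it suffices to see that each can be satisfied. This is clear for (a). If $\chi$ is not central, a Levi subgroup containing $T$ has a root $\alpha$ whose $\fk{sl}_2$-triple $(E_\alpha,H_\alpha,F_\alpha)$ satisfies $\chi(H_\alpha)\neq0$. For $f=E_\alpha+F_\alpha t^{n-1}$ we find $\sigma_{n-1}=-\alpha(h)H_\alpha$, so (b) holds for $\chi$.

The group $|k^\times|/\rho^{\mathbb Z}$ is infinite. So there are arbitrarily large $\lambda\in k$ such that $|\lambda^{-1}\chi(\sigma_{n-1})|\notin\rho^{\mathbb Z}$ for all non-central weights $\chi$. Take such a $\lambda$, large enough for the estimates below, and let $\cU$ be the set of all $b$ of the form \eqref{eq:b}. For $b\in\cU$ let $\xi$, $g$, $\beta$ be given by Lemma \ref{lem:normal}. As $\delta$ and $b$ have no residue, we obtain
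\begin{equation}\label{eq:res}
\Res\chi(\beta)=0\ \text{ if $\chi$ is central},\qquad \Res\chi(\beta)\notin\mathbb Z\ \text{ otherwise}.
\end{equation}
Indeed, in the second case the residue has absolute value $|\lambda^{-1}\chi(\sigma_{n-1})|$.

\emph{Step 2: a stable line on the annulus.} Let $w\in V\otimes\cO$ have coprime coordinates and span a stable line. Then $w'+bw=\mu w$ with $\mu\in\cO$. The vector $\tilde w=g^{-1}w$ satisfies $\tilde w'+\beta\tilde w=\mu\tilde w$. On $V_\chi$ the matrix $\beta$ acts as $\chi(\beta)+\nu$, where $\nu$ is its component in $\fk u\otimes\cA_\rho$. By \eqref{eq:normal} we have $\|\nu\|_\rho=O(\lambda^{-1})$.

We may assume that $\fk u$ is strictly upper triangular in the chosen basis of each $V_\chi$. If $\tilde w$ has a non-zero component in $V_\chi$, the last non-zero coordinate $y$ of this component satisfies
\[
y'=(\mu-\chi(\beta))\,y .
\]
By (A2), $y$ is a unit of $\cA_\rho$, and by (A1), $\|\mu-\chi(\beta)\|_1\leq1$. For distinct weights $\chi_1,\chi_2$ the norm $\|\chi_1(\beta)-\chi_2(\beta)\|_1$ equals $|\lambda|\,|\chi_1(h)-\chi_2(h)|>1$. Hence $\tilde w$ lies in a single space $V_\chi\otimes\cA_\rho$. Since $\mu$ has no residue, $\Res(y'/y)=-\Res\chi(\beta)$. This number is an integer by (A1), so \eqref{eq:res} gives
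\begin{equation}\label{eq:wind}
\Res(y'/y)=0 .
\end{equation}

Put $z=\tilde w/y$, so that $z'=-\nu z$. Let $v\in V_\chi\otimes\Omega$ be the constant term of the Laurent series $z$. It is non-zero, because one coordinate of $z$ is $1$. Define
\[
|v|_*=\max_j|f_jv| .
\]
By (a), the $f_j$ generate the Lie algebra $\fk d$. Hence $|xv|=O(|x|\,|v|_*)$ for $x\in\fk d\otimes\Omega$, and in particular for $x\in\fk u\otimes\Omega$, by Lemma \ref{lem:d}. We have $z=v-I(\nu z)$. Since $\nu$ is strictly triangular, iteration gives $z=\sum_{i<\dim V}(-I\nu)^iv$. Applying (A3) along a fixed chain of radii from $\rho$ down to $1$, we get $\|z-v\|_1=O(|\lambda|^{-1}|v|_*)$. Expanding $g=\exp\xi$ and using \eqref{eq:normal}, we conclude that
\begin{equation}\label{eq:gz}
w/y=gz=z-\lambda^{-1}t^{-n}fv+O(|\lambda|^{-2}|v|_*)
\end{equation}
in the norm $\|\cdot\|_1$.

\emph{Step 3: extension across the hole.} Let $\ell$ be a coordinate with $|\ell(v)|=|v|$. Since $|v|_*=O(|v|)$, formula \eqref{eq:gz} gives $\ell(gz)=\ell(v)(1+O(\lambda^{-1}))$. By \eqref{eq:wind}, the power series $\ell(w)=y\,\ell(gz)$ is therefore a unit of $\cA_1$ whose dominant monomial is constant. By (A1), the series
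\[
\frac{\ell(v)}{\ell(w)}\,w=\big(1+O(\lambda^{-1})\big)\,gz
\]
contains no negative powers of $t$. Project it to the sum of the weight spaces other than $V_\chi$. This kills $z$ and fixes $fv$. By \eqref{eq:gz} the projection equals
\[
-\lambda^{-1}\sum_{j<n}(f_jv)\,t^{j-n}+O(|\lambda|^{-2}|v|_*).
\]
All the exponents $j-n$ are negative, so $|v|_*=O(|\lambda|^{-1}|v|_*)$. For large $|\lambda|$ this forces $|v|_*=0$. Then $\fk dv=0$, so $z=v$ and $w=yv$. Finally, the line $\Omega v$ is stable under $\fk t+\fk d=\fk n$, hence under $N$.
\end{proof}

\section{Lifting full connections}\label{sec:lifting}
Let $P=\Spec R$ be a $G$-torsor over $X$, and let $N$ be a normal subgroup of $G$ generated by tori. We fix a full connection on $P/N$ and a lift $\nabla_0$ of it to $P$. Since $P/N$ is integral and $N$ is connected, $R$ is a domain. Our task is to choose $a\in\Hom_A(L,\fk n_P)$ so that $\nabla_0+a$ is full. We first control $a$ on a disc, and then its image in the torus $N/[N,N]$.

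\subsection{Approximation along a trajectory}
In the next lemma $\partial$ acts on $R$ through $\nabla_0$. Recall that $\fk n_P\subseteq R\otimes\fk n$.

\begin{lemma}\label{lem:runge}
Let $\cU\subseteq\fk n\otimes\cO$ be an open set which meets $\fk n\otimes k[t]$. After multiplying $\partial$ by a constant, there are an injective $k$-algebra map $\tau:R\to\cO$ with $\tau\circ\partial=\ddt\circ\tau$, and an element $a\in\Hom_A(L,\fk n_P)$ with $\tau(a(\partial))\in\cU$.
\end{lemma}
\begin{proof}
Choose a smooth point $q_0\in P(k)$ over a point $x_0$ at which $\partial$ does not vanish. Then $\partial$ generates $L$ at $x_0$. Choose generators $r_i$ of $R$ with $|r_i(q_0)|\leq1$, and write each $\partial r_i$ as a polynomial in the generators. After scaling $\partial$, the coefficients of these polynomials have absolute value at most $\rho^{-3}$. Since $|1/j!|\leq\rho^j$, the Taylor series
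\[
\tau_q(r)=\sum_{j\geq0}(\partial^jr)(q)\,\frac{t^j}{j!}
\]
converges in $\cO$ for each $r\in R$, uniformly for $q$ in the open set $\{q\in P(\Omega):|r_i(q)|\leq1\text{ for all }i\}$. So $\tau_q$ is a differential homomorphism, and $\tau_q(r)$ depends continuously on $q$. The map $\tau_{q_0}$ takes values in the closure $\cO_0$ of $k[t]$.

Choose $y\in A$ with $y(x_0)=0$ and $(\partial y)(x_0)=1$. Choose $a_1,\dots,a_m\in\Hom_A(L,\fk n_P)$ such that the values $a_i(\partial)(q_0)$ form a basis of $\fk n$. Replace $(\partial,y,a_i)$ by $(c\partial,y/c,a_i/c)$, with $c\in k^\times$. As $c\to0$, the series $\tau_{q_0}(y)$ tends to $t$, and $\tau_{q_0}(a_i(\partial))$ tends to its constant term. For small $c$, therefore, the polynomials in $\tau_{q_0}(y)$ are dense in $\cO_0$, and the $\tau_{q_0}(a_i(\partial))$ form an $\cO_0$-basis of $\fk n\otimes\cO_0$. Hence some $a\in\sum k[y]a_i$ satisfies $\tau_{q_0}(a(\partial))\in\cU$.

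The same holds for $\tau_q$ if $q$ is close to $q_0$. By the implicit function theorem over $\Omega$, there are points $q$ arbitrarily close to $q_0$ whose \'etale coordinates are algebraically independent over $k$. Evaluation at such a point is injective on $R$, so $\tau=\tau_q$ is injective.
\end{proof}

\subsection{The toric quotient}
We use Ax's theorem \cite[Theorem 3]{Ax} in the following form. In a differential field with constants $k$, suppose that $\partial x_i=\partial y_i/y_i$ for $1\leq i\leq m$, and that these derivatives are linearly independent over $\mathbb Q$. Then the $x_i$ and $y_i$ generate a field of transcendence degree greater than $m$ over $k$.

\begin{lemma}\label{lem:torus}
Let $\nabla$ be a connection on $P$ which is full on $P/N$. There are $a_1\in\Hom_A(L,\fk n_P)$ and a finitely generated subfield $k_0\subset k$ such that $\nabla+ca_1$ is full on $P/[N,N]$ for every $c\in k\setminus k_0$.
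\end{lemma}
\begin{proof}
Let $F$ be the function field of $P/N$, and let $\Lambda$ be the character group of $N$. By Hilbert's Theorem 90, the function field of $P/[N,N]$ is generated over $F$ by semi-invariants $y_\chi$ for $\chi\in\Lambda$. They can be chosen multiplicative in $\chi$, and those indexed by a basis of $\Lambda$ are algebraically independent. For the connection $\nabla+ca_1$ we have
\[
\partial y_\chi/y_\chi=\theta_\chi+c\,\eta_\chi,\qquad \eta_\chi=d\chi(a_1(\partial)),
\]
where $\theta_\chi,\eta_\chi\in F$ are additive in $\chi$. We choose $a_1$ so that $\eta_\chi\neq0$ for all $\chi\neq0$. For this it suffices that, at one point of $P$, the image of $a_1(\partial)$ in $\Lie(N/[N,N])$ has coordinates that are linearly independent over $\mathbb Q$. By (KO), we must show that $\theta_\chi+c\eta_\chi$ is not a logarithmic derivative in $F$ when $\chi\neq0$.

Let $E\subset F$ be the finite-dimensional $k$-space spanned by the $\theta_\chi$ and the $\eta_\chi$. Adjoin to $F$ primitives of the elements of $E$, without adding constants. The resulting field has finite transcendence degree over $k$. By Ax's theorem, the logarithmic derivatives in $F$ that lie in $E$ span a finite-dimensional $\mathbb Q$-space. Fix a basis of $E$. There is then a finitely generated field $k_0$ which contains the coordinates of these logarithmic derivatives and of all the $\theta_\chi$ and $\eta_\chi$. If $c\notin k_0$ and $\chi\neq0$, some coordinate of $\theta_\chi+c\eta_\chi$ lies outside $k_0$.
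\end{proof}

\subsection{The lifting theorem}
We can now prove our main result.

\begin{theorem}\label{thm:main}
Let $(A,L)$ be a differential base, $P$ a $G$-torsor over $\Spec A$, and $N$ a normal subgroup of $G$ generated by tori. Then every full connection on $P/N$ lifts to a full connection on $P$.
\end{theorem}
\begin{proof}
Let $V$ be the representation of Lemma \ref{lem:test}, and let $\cU$ be given for it by Proposition \ref{prop:local}. Take $\tau$ and $a$ as in Lemma \ref{lem:runge}, and apply Lemma \ref{lem:torus} to $\nabla_0+a$. An algebraically closed field is not finitely generated, so $k\setminus k_0$ is non-empty. It is stable under multiplication by $p$, so it contains arbitrarily small elements $c$. Replacing $a$ by $a+ca_1$, we may therefore assume both that $\nabla=\nabla_0+a$ is full on $P/[N,N]$ and that $b=\tau(a(\partial))$ lies in $\cU$.

Let $P'\subseteq P_K$ and $G'$ be as in (PV) for the connection $\nabla$, and put $N'=G'\cap N$. We have $G'[N,N]=G$, so it remains to prove that $[N,N]\subseteq N'$. By Lemma \ref{lem:test}, it suffices to show that every $N'$-stable subspace $W\subseteq V$ is $N$-stable.

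The map $\tau$ embeds $K$ in $\cM$ as a differential field. It also defines a point $q\in P(\cM)$, and in this frame $\nabla$ is $\ddt+b$. Let $\Mb$ be an algebraic closure of $\cM$. Since $NG'=G$, there is $\gamma\in N(\Mb)$ with $q\gamma\in P'(\Mb)$, and the coset $\gamma N'(\Mb)$ is unique. The matrix of $\nabla$ in the frame $q\gamma$ is $\gamma^{-1}b\gamma+\gamma^{-1}\gamma'$. It lies in $\fk n\otimes\Mb$ by this formula, and in $\fk g'\otimes\Mb$ because $q\gamma$ is a point of $P'$. So it lies in $\Lie(N')\otimes\Mb$ and preserves $W\otimes\Mb$.

It follows that the subspace $\gamma(W\otimes\Mb)$ of $V\otimes\Mb$ is stable under $\ddt+b$. By the uniqueness of the coset, this subspace is invariant under the Galois group of $\Mb/\cM$, and hence it is defined over $\cM$. By Proposition \ref{prop:local} it is stable under $N(\Mb)$. Applying $\gamma^{-1}$, we see that it equals $W\otimes\Mb$. Thus $W$ is $N$-stable.
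\end{proof}

\section{The inverse problem for groups and for groupoids}\label{sec:inverse}
Theorem \ref{thm:main} shows that, once the torsor is given, the only obstructions to an embedding problem come from vector groups. We make this precise, and then read off the solution of the inverse problem.

\subsection{Reduction to vector groups}
For an algebraic group $N$, let $N_0$ be the common kernel of all homomorphisms $N^\circ\to\Ga$. Then $N^\circ/N_0$ is a vector group, dual to $\Hom(N^\circ,\Ga)$.

\begin{corollary}\label{cor:vector}
Let $P$ be an irreducible $G$-torsor over $X$, and let $N$ be any normal subgroup of $G$. A full connection on $P/N$ lifts uniquely to $P/N^\circ$, and this lift is full. Every full connection on $P/N_0$ lifts to a full connection on $P$.
\end{corollary}
\begin{proof}
The first assertion holds because $P/N^\circ\to P/N$ is finite \'etale, and a finite extension of differential fields with constants $k$ adds no constants.

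For the second, put $U=N^\circ/N^t$. This group is unipotent and $N_0/N^t=[U,U]$. Take any lift of the connection to $P/N^t$, with Galois group $G'$. Then $G'[U,U]=G/N^t$, so $G'\cap U$ maps onto $U/[U,U]$. As $U$ is nilpotent, $G'$ contains $U$, and the lift is full. Now apply Theorem \ref{thm:main} to $N^t$.
\end{proof}

\subsection{The criterion}
Let $Y=\Spec B$ be an irreducible finite \'etale Galois cover of $X$ with group $\Gamma$. Write $L^*=\Hom_A(L,A)$, and let $d:\Frac B\to\Frac B\otimes_AL^*$ be the map given by the action of $L$. We define the $\Gamma$-module
\[
\cH(Y)=\frac{B\otimes_AL^*}{(B\otimes_AL^*)\cap d(\Frac B)} .
\]
If the base is simple, Remark \ref{rem:simple} shows that $\cH(Y)$ is the cokernel of $d:B\to B\otimes_AL^*$. If moreover $L=A\partial$, then $\cH(Y)=B/\partial B$.

\begin{theorem}\label{thm:criterion}
Let $(A,L)$ be a differential base and $P$ a $G$-torsor over $\Spec A$. Put $\Gamma=G/G^\circ$ and $Y=P/G^\circ$. Then $P$ has a full connection if and only if $Y$ is irreducible and there is an injective $\Gamma$-linear map $\Hom(G^\circ,\Ga)\to\cH(Y)$.
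\end{theorem}
\begin{proof}
Irreducibility is necessary, so we assume it. By Corollary \ref{cor:vector} we may replace $G$ by $G/G_0$. This group is $W\rtimes\Gamma$, where $W$ is the vector group with dual $W^*=\Hom(G^\circ,\Ga)$. The quotient $P/\Gamma$ is a torsor under a vector bundle on the affine scheme $X$, so it has a section. Hence $R=B\otimes\Sym W^*$.

The connections on $P$ now correspond to the $\Gamma$-linear maps $\varphi:W^*\to B\otimes_AL^*$, by the rule $\partial\ell=\varphi(\ell)(\partial)$ for $\ell\in W^*$. By (KO), the connection is full exactly when the induced map $W^*\to\cH(Y)$ is injective. Since $\Gamma$ is finite, every $\Gamma$-linear map $W^*\to\cH(Y)$ is induced by some $\varphi$.
\end{proof}

For connected groups we can use the trivial torsor. On affine space every connected finite \'etale cover is trivial. This gives the following.

\begin{corollary}\label{cor:connected}
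A connected group $G$ is a Galois group over $(A,L)$ if and only if $\dim\Hom(G,\Ga)\leq\dim\cH(X)$. In particular, every group generated by tori is a Galois group over every differential base.

If $\partial$ is a simple derivation of a polynomial ring $A$, the Galois groups over $A$ are exactly the connected groups $G$ with $\dim\Hom(G,\Ga)\leq\dim A/\partial A$.
\end{corollary}

\begin{example}
Over the ring of Example \ref{ex:bases}(2), a connected group occurs if and only if it has no quotient $\Ga^2$. Over the ring of Example \ref{ex:bases}(3), it occurs if and only if it has no quotient $\Ga$. So the obstruction found by Ramis is present in every dimension.
\end{example}

\subsection{Galois groupoids}\label{ssec:groupoids}
Suppose that $(A,L)$ is simple. We recall the Tannakian dictionary from \cite{Andre,Deligne,Maurischat}. The finitely generated differential modules are projective and form a Tannakian category $\Diff_A$. The fibre at a point $x_0\in X(k)$ identifies it with the category of representations of a proalgebraic group $\pi$, the \emph{differential fundamental group}. Surjections $\pi\to G$ correspond to $G$-torsors $P$ with a full connection and a point over $x_0$.

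The Hopf algebroid reconstructed from $\Diff_A$ and its forgetful functor is the finite dual $U^\circ$ of \cite{EG}, and $\pi$ is its isotropy group at $x_0$. If $V$ is a faithful representation of $G$, the Galois groupoid of the module $V_P$ is $(P\times P)/G$, with Hopf algebroid $(R\otimes R)^G\subseteq U^\circ$. Theorem \ref{thm:criterion} therefore takes the following form.

\begin{corollary}\label{cor:groupoid}
Over a simple differential base, the Galois groupoids of differential modules are exactly the groupoids $(P\times P)/G$, where $P$ is an irreducible $G$-torsor such that $\Hom(G^\circ,\Ga)$ embeds equivariantly in $\cH(P/G^\circ)$.
\end{corollary}

\section{Application: Polynomial rings, the first Painlev\'e equation and affine curves}\label{sec:appl}
We first give a condition under which the linear obstructions disappear. For polynomial rings it leads to a complete description of the group $\pi$. In the last subsection we return to dimension one.

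\subsection{Trajectories with infinitely many poles}
Let $\partial$ be a simple derivation of $A$ and $L=A\partial$. We consider the condition
\begin{equation}\tag{$*$}\label{eq:star}
\dim_k M/\partial M=\infty\quad\text{for every non-zero $M$ in $\Diff_A$.}
\end{equation}
It never holds on a curve, where de Rham cohomology is finite-dimensional.

\begin{proposition}\label{prop:poles}
Suppose that $k\subseteq\mathbb C$ and that $\partial t=1$ for some $t\in A$. Let $\phi$ be a differential $k$-homomorphism from $A$ to the meromorphic functions on $\mathbb C$ which sends $t$ to the coordinate. If some element of $\phi(A)$ has infinitely many poles, then \eqref{eq:star} holds.
\end{proposition}
\begin{proof}
Let $S$ be the discrete set of all poles of elements of $\phi(A)$. Let $\Delta$ be an open disc containing $m$ points of $S$, and put $Z=\Delta\setminus S$. For each $s\in S\cap\Delta$, a product of an element of $\phi(A)$ with a complex polynomial in $t$ has a simple pole at $s$ and no other pole in $\Delta$. So the closure of $\mathbb C\,\phi(A)$ in the algebra $\mathscr O(Z)$ of holomorphic functions contains $t$ and all the functions $1/(t-s)$. By Runge's theorem this closure is $\mathscr O(Z)$. Hence $M\otimes\mathbb C$ has dense image in $M\otimes_A\mathscr O(Z)$.

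The cokernel of $\partial$ on the latter space is the group $H^1$ of a local system on $Z$. It is finite-dimensional, and its dimension is at least $(m-1)\operatorname{rank}M$, because $Z$ has Euler characteristic $1-m$. A continuous map of Fr\'echet spaces with finite-dimensional cokernel has closed range. So $(M/\partial M)\otimes\mathbb C$ maps onto this $H^1$. Finally, $m$ is arbitrarily large.
\end{proof}

\begin{example}\label{ex:painleve}
The proposition applies to the following two rings, for any algebraically closed $k\subseteq\mathbb C$.
\begin{enumerate}
\item The Riccati--Airy ring $k[t,y]$, with $\partial t=1$ and $\partial y=t-y^2$. It is simple, since the Airy equation has Galois group $\mathrm{SL}_2$ and so this Riccati equation has no algebraic solution. The solution $y=\mathrm{Ai}'/\mathrm{Ai}$ has infinitely many poles.
\item The Painlev\'e ring $k[t,y,z]$, with $\partial t=1$, $\partial y=z$ and $\partial z=6y^2+t$. It is simple, since no solution of the first Painlev\'e equation satisfies an algebraic differential equation of lower order over $\mathbb C(t)$, see \cite{Nishioka}. All solutions are meromorphic on $\mathbb C$ and have infinitely many poles \cite{GLS}.
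\end{enumerate}
\end{example}

\subsection{The differential fundamental group}
We use Raghunathan's theorem \cite{Raghunathan}: over $k$, a torsor on affine space under a connected reductive group is trivial. The same then holds for every connected group, since torsors under vector bundles on an affine scheme are trivial.

\begin{theorem}\label{thm:universal}
Let $\partial$ be a simple derivation of a polynomial ring $A$ that satisfies \eqref{eq:star}. Then $\pi$ is connected and has the following property:
\begin{enumerate}
\item[(E)] for every surjection $G\to H$ of connected algebraic groups, every surjection $\pi\to H$ lifts to a surjection $\pi\to G$.
\end{enumerate}
If $k$ is countable, then $\pi$ and the tensor category $\Diff_A$ depend neither on $\partial$ nor on the number of variables.
\end{theorem}
\begin{proof}
The group $\pi$ is connected by Corollary \ref{cor:connected}. For (E), let $N$ be the kernel of $G\to H$. The $H$-torsor attached to $\pi\to H$ is trivial, so it is $P/N$ for $P=X\times G$. We must lift its full connection to a full connection on $P$. By Corollary \ref{cor:vector} we may assume that $N$ is a vector group $W$. By induction on its length, we may assume that $W$ is an irreducible representation of $H$.

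Write $P/W=\Spec R_1$ and $F=\Frac R_1$. The $W$-torsor $P\to P/W$ is trivial, so $R=R_1\otimes\Sym W^*$. A lift of the connection is described by $\partial\ell=\ell(\theta)$ for $\ell\in W^*$, where $\theta\in R_1\otimes W$. As the lift varies, $\theta$ runs over a coset of $W_P=(R_1\otimes W)^H$. The subspace $\{\ell\in W^*:\ell(\theta)\in\partial F\}$ is $H$-stable, because $G$ acts on $R$ by differential automorphisms. By (KO) and the irreducibility of $W$, a lift that is not full therefore has $\theta\in\partial F\otimes W$.

Suppose that no lift is full. Then every $a\in W_P$ has the form $\partial y$ with $y\in F\otimes W$, and Remark \ref{rem:simple} gives $y\in R_1\otimes W$. The map $h\mapsto h\cdot y-y$ is a regular cocycle of $H$ with values in the constants $W$. If it is a coboundary, then $y$ can be chosen invariant, and $a\in\partial W_P$. We obtain an injection of $W_P/\partial W_P$ into the finite-dimensional space $H^1(H,W)$. This contradicts \eqref{eq:star} and proves (E).

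If $k$ is countable, then $\Diff_A$ has countably many isomorphism classes, so $\pi$ is the limit of a sequence of algebraic quotients. Let $\pi'$ be another connected group with this property and with (E). Suppose that a common algebraic quotient $H$ of $\pi$ and $\pi'$ is given. Choose an algebraic quotient $G$ of $\pi$ which dominates $H$ and the next term of the sequence for $\pi$. By (E) for $\pi'$, the group $G$ is a common quotient, compatibly with $H$. Starting from the trivial group and exchanging the roles of $\pi$ and $\pi'$ at each step, we obtain an isomorphism $\pi\cong\pi'$ in the limit.
\end{proof}

\begin{corollary}
Over $\overline{\mathbb Q}$, the differential modules over the Riccati--Airy ring and over the Painlev\'e ring form equivalent tensor categories. The two finite duals have isomorphic isotropy groups, and every connected algebraic group is a Galois group over both rings.
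\end{corollary}

Property (E) is the analogue, for connected groups, of the solvability of embedding problems behind Matzat's conjecture for function fields \cite{FW}. It fails for the first Weyl algebra, that is for $A=k[x]$, where $\Ga$ is not a quotient of $\pi$.

\subsection{Comparison with Ramis's theorem}
We check that in dimension one Theorem \ref{thm:criterion} gives back the classical criterion.

\begin{corollary}[Ramis, for $k=\mathbb C$]\label{cor:ramis}
Let $X$ be a smooth curve of genus $g$ with $s\geq1$ punctures, and let $L=\Der_k(A)$. Then $G$ is a Galois group over $X$ if and only if $G/G^t$ has a Zariski dense subgroup generated by $2g+s-1$ elements.
\end{corollary}
\begin{proof}
Let $\Phi$ be the free group of rank $2g+s-1$. Its profinite completion is the \'etale fundamental group of $X$. So the irreducible covers $Y$ with group $\Gamma=G/G^\circ$ come from the surjections $\Phi\to\Gamma$. Some finite subgroup of $G$ maps onto $\Gamma$ \cite[Lemme 5.11]{BS}, and $\Phi\to\Gamma$ lifts to it. Hence every such $Y$ is $P/G^\circ$ for some torsor $P$.

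Let $\Phi_1$ be the kernel of $\Phi\to\Gamma$, and write $G/G_0=W\rtimes\Gamma$. By the Lefschetz principle and comparison with singular cohomology, $\cH(Y)=H^1_{\mathrm{dR}}(Y)$ is isomorphic to $\Hom(\Phi_1,k)$ as a $\Gamma$-module. The condition of Theorem \ref{thm:criterion} thus asks for an equivariant homomorphism $\Phi_1\to W$ whose image spans $W$. Since $H^2(\Gamma,W)=0$, this is equivalent to the existence of a lift $\Phi\to W\rtimes\Gamma$ with dense image. As in the proof of Corollary \ref{cor:vector}, a subgroup of $G/G^t$ is dense if and only if its image in $W\rtimes\Gamma$ is dense.
\end{proof}

On a curve the space $\cH(X)$ is determined by topology. In higher dimension it depends on the derivation. It is finite-dimensional for the locally finite derivations of Example \ref{ex:bases}(2) and (3), and infinite-dimensional in Example \ref{ex:painleve}. We have not been able to settle the following question. A positive answer would make Corollary \ref{cor:connected} completely explicit for simple derivations.

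\begin{problem}\label{problem}
Let $\partial$ be a simple derivation of a finitely generated $k$-algebra $A$ of dimension at least two. If $\partial$ is not locally finite, is $A/\partial A$ infinite-dimensional?
\end{problem}

\begin{thebibliography}{99}

\bibitem{Andre} Y.~Andr\'e, \emph{Diff\'erentielles non commutatives et th\'eorie de Galois diff\'erentielle ou aux diff\'erences}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{34} (2001), 685--739.

\bibitem{Ax} J.~Ax, \emph{On Schanuel's conjectures}, Ann. of Math. \textbf{93} (1971), 252--268.

\bibitem{BHH} A.~Bachmayr, D.~Harbater and J.~Hartmann, \emph{Differential Galois groups over Laurent series fields}, Proc. London Math. Soc. \textbf{112} (2016), 455--476.

\bibitem{BHHW} A.~Bachmayr, D.~Harbater, J.~Hartmann and M.~Wibmer, \emph{Differential embedding problems over complex function fields}, Doc. Math. \textbf{23} (2018), 241--291.

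\bibitem{BW} J.~Bell and M.~Wibmer, \emph{A Gasch\"utz lemma for linear algebraic groups with applications to the Riemann--Hilbert correspondence}, arXiv:2610.38919.

\bibitem{Borel} A.~Borel, \emph{Linear Algebraic Groups}, second edition, Springer, 1991.

\bibitem{BS} A.~Borel and J.-P.~Serre, \emph{Th\'eor\`emes de finitude en cohomologie galoisienne}, Comment. Math. Helv. \textbf{39} (1964), 111--164.

\bibitem{Deligne} P.~Deligne, \emph{Cat\'egories tannakiennes}, in The Grothendieck Festschrift, Vol.~II, Birkh\"auser, 1990, 111--195.

\bibitem{EG} L.~El Kaoutit and J.~G\'omez-Torrecillas, \emph{On the finite dual of a cocommutative Hopf algebroid. Application to linear differential matrix equations and Picard--Vessiot theory}, Bull. Belg. Math. Soc. Simon Stevin \textbf{28} (2021).

\bibitem{Feng} R.~Feng, \emph{Inverse problem in difference Galois theory}, arXiv:2611.11397.

\bibitem{FW} R.~Feng and M.~Wibmer, \emph{Differential Galois groups, specializations and Matzat's conjecture}, Mem. Amer. Math. Soc.; arXiv:2209.01581.

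\bibitem{GLS} V.~I.~Gromak, I.~Laine and S.~Shimomura, \emph{Painlev\'e Differential Equations in the Complex Plane}, de Gruyter, 2002.

\bibitem{Hartmann} J.~Hartmann, \emph{On the inverse problem in differential Galois theory}, J. Reine Angew. Math. \textbf{586} (2005), 21--44.

\bibitem{Kedlaya} K.~S.~Kedlaya, \emph{$p$-adic Differential Equations}, Cambridge University Press, 2010.

\bibitem{Kolchin} E.~R.~Kolchin, \emph{Algebraic groups and algebraic dependence}, Amer. J. Math. \textbf{90} (1968), 1151--1164.

\bibitem{Kovacic} J.~Kovacic, \emph{The inverse problem in the Galois theory of differential fields}, Ann. of Math. \textbf{89} (1969), 583--608.

\bibitem{Maurischat} A.~Maurischat, \emph{Picard--Vessiot theory of differentially simple rings}, J. Algebra \textbf{409} (2014), 162--181.

\bibitem{MS} C.~Mitschi and M.~F.~Singer, \emph{Connected linear groups as differential Galois groups}, J. Algebra \textbf{184} (1996), 333--361.

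\bibitem{Nishioka} K.~Nishioka, \emph{A note on the transcendency of Painlev\'e's first transcendent}, Nagoya Math. J. \textbf{109} (1988), 63--67.

\bibitem{Pop} F.~Pop, \emph{\'Etale Galois covers of affine smooth curves}, Invent. Math. \textbf{120} (1995), 555--578.

\bibitem{Bourbaki} M.~van der Put, \emph{Recent work on differential Galois theory}, S\'eminaire Bourbaki, exp.~849, Ast\'erisque \textbf{252} (1998), 341--367.

\bibitem{PS} M.~van der Put and M.~F.~Singer, \emph{Galois Theory of Linear Differential Equations}, Springer, 2003.

\bibitem{Raghunathan} M.~S.~Raghunathan, \emph{Principal bundles on affine space}, in C.~P.~Ramanujam, a Tribute, Springer, 1978, 187--206.

\bibitem{Ramis} J.-P.~Ramis, \emph{About the inverse problem in differential Galois theory: the differential Abhyankar conjecture}, in The Stokes Phenomenon and Hilbert's 16th Problem, World Scientific, 1996.

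\bibitem{TT} C.~Tretkoff and M.~Tretkoff, \emph{Solution of the inverse problem of differential Galois theory in the classical case}, Amer. J. Math. \textbf{101} (1979), 1327--1332.

\end{thebibliography}

\end{document}
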